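\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{LT}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{caveat*}{Caveat}
\numberwithin{equation}{section}

\def\ind{\mathrm{index}}
\def\loc{\mathrm{loc}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\K{\mathbb{K}}
\def\cH{\mathcal{H}}
\def\cC{\mathcal{C}}

\begin{document}

\title[Robust cycles near cycles of arbitrary coindex]
{Robust cycles near heterodimensional cycles of arbitrary coindex: perturbations of high regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a heterodimensional cycle of arbitrary coindex yields $C^1$-robust heterodimensional cycles after a $C^r$-small perturbation, for every $r\le\infty$, if it satisfies either a topological separation condition or an inequality between its multipliers. With no condition on the cycle, the same holds in the $C^{1+\alpha}$ topology for an explicit range of $\alpha>0$. We assume neither partial hyperbolicity nor any connection between strong invariant manifolds. The proof combines a renormalization scheme with a global study of the manifold of heteroclinic points.
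\end{abstract}
\maketitle

\section{Introduction}

A heterodimensional cycle between two saddles can always be destroyed by a small perturbation. The goal of this paper is to show that smooth perturbations can also replace it by cycles that cannot be destroyed, however far apart the indices of the saddles are. We begin with the three topics involved: robust cycles, higher coindex, and renormalization.

\subsection*{Blenders and robust cycles}
The \emph{index} of a saddle is the dimension of its unstable manifold. Two saddles $P,Q$ with $\ind(P)<\ind(Q)$ form a \emph{heterodimensional cycle} if the unstable manifold of each orbit meets the stable manifold of the other. The difference of the indices is the \emph{coindex}. A \emph{$C^1$-robust cycle} is a pair of hyperbolic basic sets of different indices whose continuations are related in this way for all $C^1$-close diffeomorphisms.

Using blenders \cite{BD96}, Bonatti and D\'iaz proved that cycles of coindex one are $C^1$-approximated by robust cycles \cite{BD08}. D\'iaz, Kiriki and Shinohara \cite{DKS} asked for such results in higher regularity. Near certain non-transverse cycles in dimension three, they obtained blenders by $C^r$ perturbations and one robust connection by $C^{1+\alpha}$ perturbations. D\'iaz and P\'erez \cite{DP} obtained robust cycles in a related setting. The case of coindex one was then settled by Li and Turaev, whose result we shall use.

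\begin{LT}[{\cite[Theorem A]{LT}}]
For $r=1,\dots,\infty$, a $C^r$ diffeomorphism with a heterodimensional cycle of coindex one is a $C^r$-limit of diffeomorphisms with $C^1$-robust cycles.
\end{LT}

\subsection*{Cycles of higher coindex}
There are examples of robust cycles of any coindex \cite{BKR}. Concerning the bifurcations of a given cycle, the closest work to ours is that of Barrientos, D\'iaz, Ki, Lizana and P\'erez \cite{BDKLP}. They treat partially hyperbolic cycles of coindex two that are \emph{non-escaping}, which involves the strong invariant manifolds of the saddles in the cycle. They obtain robust cycles of coindices one and two by $C^1$ perturbations.

Here is, informally, what changes when the coindex $k$ exceeds one. The unfolding parameter has $k$ components. When the leading multipliers are real, it prescribes both the time that an orbit close to the cycle spends near $P$ and the time that it spends near $Q$. So there is a single return map, while the constructions in coindex one need several. We find the missing return maps far from the given heteroclinic orbit, by following the $k$-dimensional manifold $W^u(Q)\cap W^s(P)$.

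\subsection*{Renormalization}
We choose the sojourn times so that the weakest contraction of $P$ balances the $k$-th weakest expansion of $Q$. The return maps then converge to an iterated function system in dimension one or two. It lives on a curve or a surface in $W^u(Q)\cap W^s(P)$, which we call a \emph{slice}. The topology of the slice forces this limit system to have a cycle. In one case the cycle comes from a H\'enon-like endomorphism of the plane, see Proposition~\ref{p.henon}.

\subsection*{Definitions and statements of the results}
Let $f$ be a diffeomorphism of a closed manifold with a heterodimensional cycle associated to $P$ and $Q$, where $\ind(P)<\ind(Q)$. Let $\cC$ be the chain recurrence class that contains the cycle.

The cycle is \emph{separated} if the connected components of $\cC$ containing the points of the two saddle orbits meet $W^u(P)\cup W^s(Q)$ only along these orbits. For example, this holds if $\cC$ lies in a skew product over a horseshoe, with $P$ attracting and $Q$ repelling in the fibers, whatever the fiber maps are. Indeed, the components then lie in fibers, and $W^u(P)\cup W^s(Q)$ meets periodic fibers only along the two orbits.

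Let $\lambda_1$ be a stable multiplier of $P$ of largest modulus, and let $\sigma$ be the largest modulus of all multipliers of $P$. Put
\[
\theta_P=\frac{\log|\lambda_1|^{-1}}{\log\sigma},\qquad \theta=\min(\theta_P,\theta_Q)>0,
\]
where $\theta_Q$ is defined in the same way for $Q$ and $f^{-1}$.

\begin{theorem}\label{t.main}
Let $r\in[1,\infty]$ and let $f$ be a diffeomorphism of class $C^{\lceil r\rceil}$ with a heterodimensional cycle of any coindex. Assume one of the following:
\begin{enumerate}[(a)]
\item the cycle is separated;
\item $\theta>1$;
\item $r<1+\theta$.
\end{enumerate}
Then every $C^r$-neighborhood of $f$ contains a $C^\infty$ diffeomorphism with a $C^1$-robust cycle.
\end{theorem}

Cases (a) and (b) allow $r=\infty$. Case (a) places no restriction on the multipliers. Case (b) places none on the global dynamics: it says that the product of a stable and an unstable multiplier always has modulus less than one at $P$ and greater than one at $Q$. Case (c) applies to all cycles.

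\begin{corollary}
Every $C^2$ diffeomorphism with a heterodimensional cycle is a $C^{1+\alpha}$-limit of diffeomorphisms with $C^1$-robust cycles, for all $0<\alpha<\min(1,\theta)$.
\end{corollary}

We do not claim that the robust cycles involve $P$ and $Q$ or have the coindex of the initial cycle. The theorem also leaves one case open: a cycle that is not separated, with $\theta\le1$ and $r\ge1+\theta$.

The main step of the proof uses none of (a)--(c). In its statement, \emph{prepared} refers to conditions that every cycle satisfies after a small perturbation and possibly a time reversal, and $x^c$ is a leading linearizing coordinate on $W^s(P)$. These terms and the slices are defined in Section~\ref{s.cycles}.

\begin{theorem}\label{t.slice}
Let $f$ have a prepared cycle of coindex $k\ge2$, with $W^u(Q)$ transverse to $W^s(P)$. If $x^c$ is a proper map on some slice, then $f$ is a $C^\infty$-limit of diffeomorphisms with heterodimensional cycles of coindex one.
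\end{theorem}

When $x^c$ is not proper, heteroclinic orbits come exponentially close to a strong invariant manifold of one of the saddles. Conditions (a)--(c) serve only to turn this approach into an intersection.

\medskip
\noindent{\bf Organization of the paper.}
Section~\ref{s.center} gives a persistence criterion for cycles of limit systems and verifies it for a H\'enon-like family. Section~\ref{s.cycles} describes the local dynamics and the transitions. Section~\ref{s.renorm} contains the renormalization scheme. Theorem~\ref{t.slice} is proved in Section~\ref{s.coindex}, and Theorem~\ref{t.main} in Section~\ref{s.connect}.

\section{Cycles for center systems and H\'enon-like maps}\label{s.center}

\subsection{Conditions for the persistence of cycles}
We treat heteroclinic orbits as zeros of maps between sequence spaces, as in \cite{Pa}.

A \emph{center system} is a finite set of smooth maps $F_j(\xi,t)\in\R^c$, not necessarily invertible. Here $\xi$ ranges over an open subset of $\R^c$ and $t$ is a finite-dimensional parameter near $0$. An \emph{orbit} is a sequence of points $\xi_i$ and symbols $j_i$, $i\in\Z$, with $\xi_{i+1}=F_{j_i}(\xi_i,0)$. A periodic orbit is \emph{hyperbolic} if no multiplier has modulus one. Zero multipliers are allowed, and the index is the number of multipliers outside the unit circle.

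A \emph{connection} from $O$ to $O'$ is an orbit that is asymptotic to $O$ in the past and to $O'$ in the future, and has their symbols for large $|i|$. Along it we consider the equation
\begin{equation}\label{e.var}
\delta_{i+1}=\partial_\xi F_{j_i}(\xi_i,0)\,\delta_i+\partial_tF_{j_i}(\xi_i,0)\,\tau+h_i .
\end{equation}

\begin{definition}
A connection is \emph{unfolded} if for every bounded sequence $(h_i)$ there is $\tau$ for which \eqref{e.var} has a bounded solution. It is \emph{transverse} if one can always take $\tau=0$. A \emph{regular cycle} consists of hyperbolic periodic orbits $O,O'$ with $\ind(O')=\ind(O)+1$, an unfolded connection from $O$ to $O'$, and a transverse connection from $O'$ to $O$.
\end{definition}

\begin{remark}\label{r.test}
Suppose that a connection between hyperbolic orbits coincides with its target for $i\ge0$. By hyperbolicity, \eqref{e.var} always has a bounded solution $\delta^-$ on $i\le0$ and a bounded solution $\delta^+$ on $i\ge0$. The possible values of $\delta_0^\pm$ form affine spaces, whose directions $E^\pm$ do not depend on $h$ or $\tau$. Hence the connection is transverse if $E^-+E^+=\R^c$. It is unfolded if the differences $\delta_0^--\delta_0^+$, for $h=0$ and all $\tau$, fill $\R^c$.
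\end{remark}

\begin{lemma}\label{l.common}
Let $c\le2$. Suppose that $F_1,F_2$ have a common fixed point, hyperbolic for both, with indices differing by one. Let $\xi_1(t),\xi_2(t)$ be its continuations. If $\xi_1-\xi_2$ is a submersion at $t=0$, then there is a regular cycle.
\end{lemma}

\begin{proof}
The connections stay at the fixed point and change their symbol once. As $c\le2$, the point is a source for one map or a sink for the other. So $E^-$ or $E^+$ is $\R^c$ for the connection that lowers the index. For the other connection, take for $\delta^\pm$ the derivatives of the two continuations and use Remark~\ref{r.test}.
\end{proof}

We now add infinitely contracted variables $\eta\in\R^{s'}$ and infinitely expanded variables $v\in\R^u$. Write $Z=(\xi,\eta,v)$. Let $\hat F_j(Z,t)$ be smooth with $\hat F_j(\xi,0,0,t)=F_j(\xi,t)$, and put
\begin{equation}\label{e.R}
R_j(Z,\bar Z,t)=\bigl(\bar\xi-\hat F_j(Z,t),\ \bar\eta,\ v\bigr).
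\end{equation}
Orbits of the center system, with $\eta=v=0$, solve $R_{j_i}(Z_i,Z_{i+1},0)=0$.

\begin{lemma}\label{l.persist}
Suppose that the center system has a regular cycle, and let $R^\nu_j$ be smooth maps converging to $R_j$ in the $C^1$ topology on compact sets. For large $\nu$ there are parameters $t_\nu\to0$ such that the equations $R^\nu_{j_i}(Z_i,Z_{i+1},t_\nu)=0$ have two periodic solutions close to $O$ and $O'$, and solutions connecting them in both directions. Moreover:
\begin{enumerate}[(1)]
\item If $s'=u=0$ and $R^\nu_j=\bar\xi-F_j^\nu(\xi,t)$, these solutions form a regular cycle of $(F^\nu_j)$ at $t_\nu$.
\item If each set $\{R_j^\nu(\cdot,\cdot,t_\nu)=0\}$ lies in the graph of a local diffeomorphism, the periodic solutions are hyperbolic, with indices $u+\ind(O)$ and $u+\ind(O')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix one of the four orbits of the cycle, with its symbols. The map $((Z_i),t)\mapsto(R_{j_i}(Z_i,Z_{i+1},t))$ is $C^1$ near this orbit in $\ell^\infty$, and the maps defined by $R^\nu$ converge to it in $C^1$. In the linearized equation the last two components determine the variations of $\eta$ and $v$. What remains is \eqref{e.var}.

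For $O$ and $O'$ the derivative in $(Z_i)$ is therefore invertible. For small $t$ and large $\nu$ there is a unique solution in a ball of fixed radius, and by uniqueness it is periodic.

For the connections we use Graves' theorem \cite{G}: if a $C^1$ map between Banach spaces has a surjective derivative at a zero, then maps converging to it in $C^1$ have zeros converging to this zero. Applied to the unfolded connection, it gives $t_\nu$ and one solution. Applied to the transverse connection with $t=t_\nu$ fixed, it gives the other. Shift one of these solutions by multiples of the relevant period tending to $\pm\infty$. Every pointwise limit lies in the ball of uniqueness, so it is the periodic solution. Thus we have connections.

Item (1) holds because surjectivity is an open property. For (2), linearize the equations along a periodic solution of period $p$ and impose $\delta Z_p=\omega\,\delta Z_0$. Since $R_j^\nu$ is a submersion whose zero set is a graph, $\partial_{\bar Z}R^\nu_j$ is invertible. So the determinant of this linear system is a nonzero multiple of the characteristic polynomial of the return map, evaluated at $\omega$. It converges to $\pm\omega^{s'}\det(\omega-L)$, where $L$ is the derivative of the center system over the period. Rouch\'e's theorem on the unit circle gives the claim.
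\end{proof}

\subsection{A cycle in a H\'enon-like family}
The next maps belong to a quadratic family known from rescalings near homoclinic tangencies to saddle-foci \cite{GST}.

\begin{proposition}\label{p.henon}
The family $G_b(S,T)=(T,\ 5+bT-S^2)$ has a regular cycle at $b=-2$.
\end{proposition}

\begin{proof}
It suffices to treat $G_b^2$. Put $b=-2+t$, $\zeta=S-1$ and $e=S+T-1$. Then $G_b^2$ reads
\[
\zeta'=3-\zeta^2-2e+t(e-\zeta),\qquad e'=e(2+2\zeta-e)+t(1+\zeta+\zeta'-e).
\]
For $t=0$ the line $e=0$ is invariant and carries the map $\zeta\mapsto3-\zeta^2$. Along this line the derivative is triangular, with diagonal entries $-2\zeta$ and $2(1+\zeta)$. The orbit $O=\{-1,2\}$ has multipliers $-8$ and $0$, so its index is one. The fixed point $O'=\{\zeta_*\}$, where $\zeta_*=-(1+\sqrt{13})/2=-2.302\ldots$, is a source.

The preimages $-2,-\sqrt5,\dots$ of $-1$ under the branch $-\sqrt{3-\zeta}$ converge to $\zeta_*$. The derivative is invertible at each of them, so this connection from $O'$ to $O$ is transverse.

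For the other connection take $\zeta_0=\zeta_*$ and $\zeta_{-1}=-\zeta_*$, and then apply alternately the branches $-\sqrt{3-\zeta}$ and $\sqrt{3-\zeta}$. This sequence converges to $O$, with
\[
-0.84<\zeta_{-2}<-0.83,\qquad |1+\zeta_{-2i}|\le0.03\quad(i\ge2).
\]
The space $E^-$ contains the direction of the invariant line. By Remark~\ref{r.test}, it remains to show that the $e$-components of $\delta_0^-$ and $\delta_0^+$ differ for $\tau=1$ and $h=0$. Write the $e$-component of $\delta_i$ as $\psi_i-1$. Then \eqref{e.var} gives
\[
\psi_{i+1}=2(1+\zeta_i)\psi_i+\zeta_{i+1}-\zeta_i .
\]
The solution bounded in the future has $\psi_0=0$.

If $|1+\zeta_i|\le0.03$ and $\psi_i\in[0,30]$, then $\psi_{i+1}\in[1.1,4.9]$ and $\psi_{i+2}\in[3,28]$. Moreover $\psi_i\mapsto\psi_{i+2}$ contracts by a factor less than $0.4$. So the solution bounded in the past has $\psi_{-2}\ge0$. Hence $\psi_{-1}>3$ and $\psi_0>6\cdot3-5>0$.
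\end{proof}

\section{The heterodimensional cycles}\label{s.cycles}

Write $u=\ind(P)$ and $u+k=\ind(Q)$, with $k\ge2$, and let $s=\dim W^s(Q)$. The existence of the cycle implies $u,s\ge1$. Local invariant manifolds vary continuously, so after a small perturbation the two heteroclinic orbits can be restored by small local translations. We do this without further mention.

\begin{caveat*}
To lighten the notation we take $P$ and $Q$ to be fixed. For periodic saddles, choose the points $P,Q$ on their orbits so that $W^u(Q)$ meets $W^s(P)$, and linearize the return maps. In Section~\ref{s.connect} one then counts the time spent near the whole orbits. Nothing else changes.
\end{caveat*}

\subsection{Local dynamics at the saddle points}
List the stable multipliers $\lambda_1,\dots,\lambda_{k+s}$ of $P$ by decreasing modulus. List the unstable multipliers $\gamma_1,\dots,\gamma_{k+u}$ of $Q$ by increasing modulus. After a perturbation:
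\begin{itemize}
\item $f$ is $C^\infty$ and the multipliers of both saddles are simple;
\item only conjugate multipliers have the same modulus;
\item the logarithms of the distinct moduli are rationally independent.
\end{itemize}
Put $c=2$ if both $(\lambda_1,\lambda_2)$ and $(\gamma_{k-1},\gamma_k)$ are conjugate pairs, and $c=1$ otherwise. Put $a=k-c$. If $k=2$, $\lambda_1$ is real and $\gamma_1$ is not, we replace $f$ by $f^{-1}$. This ensures that
\begin{equation}\label{e.lead}
a=0\quad\text{or}\quad|\gamma_1|<|\gamma_{a+1}|.
\end{equation}

We make the arguments of all multipliers rational multiples of $\pi$, with one exception. If $c=2$, we choose $\arg\gamma_k$ so that $1$, $\log|\gamma_k|/\log|\lambda_1|$ and $\arg\gamma_k/2\pi$ are rationally independent.

There are no resonances. By Sternberg's theorem \cite{S}, $f$ is linear in $C^\infty$ charts
\[
(x,v)\in\R^{k+s}\times\R^u\ \text{ at }P,\qquad (y,q)\in\R^{k+u}\times\R^s\ \text{ at }Q,
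\]
where $x,q$ are stable and $v,y$ are unstable. We order the coordinates like the multipliers and write
\[
x=(x^c,x^s)\in\R^c\times\R^{a+s},\qquad y=(y^-,y^c,y^+)\in\R^a\times\R^c\times\R^u .
\]

Fix $\ell\ge1$ such that the $\ell$-th powers of all non-exceptional multipliers are positive. Denote the action of $f^\ell$ by $(\Lambda,\Lambda_u)$ on $(x,v)$ and by $(\Gamma,\Gamma_s)$ on $(y,q)$. Then $\Lambda$ multiplies $x^c$ by a number $\lambda\in(0,1)$, and $\Gamma=\mathrm{diag}(\Gamma_-,\gamma,\Gamma_+)$ with $\gamma\in\K$. Here $\K=(0,\infty)$ if $c=1$, and $\K=\mathbb C\setminus\{0\}$, acting on $\R^2=\mathbb C$, if $c=2$. By Kronecker's theorem,
\begin{equation}\label{e.dense}
\text{every $A\in\K$ is a limit of numbers $\gamma^m\lambda^n$ with $m,n\to+\infty$.}
\end{equation}

We use the dynamics to transport each chart to a neighborhood of any point of the invariant manifolds of its saddle. In particular $x$ and $y$ are global coordinates on $W^s(P)$ and $W^u(Q)$.

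\subsection{Transitions along heteroclinic orbits}
Consider first the transition from $P$ to $Q$. Fix $w\in W^u_\loc(P)$ and $N$ with $f^N(w)\in W^s_\loc(Q)$, and put $Y=y\circ f^N$. After perturbing the derivative at $w$, the matrices $\partial Y^+/\partial v$ and $\partial(Y^c,Y^+)/\partial(x^c,v)$ are invertible. Thus $(x,Y^+)$ are coordinates centered at $w$, and
\[
(Y^-,Y^c)=\varphi(x,Y^+),\qquad\varphi(0,0)=0,
\]
with $\partial\varphi^c/\partial x^c$ invertible at the origin. A linear change of $x^c$ makes this matrix the identity.

If $c=1$, some double eigenvalues of $\Lambda$ or $\Gamma$ need attention. By shears in their eigenspaces we arrange that, at the origin,
\begin{equation}\label{e.shear}
\begin{aligned}
\partial\varphi_k/\partial Y_{k+1}&=0&&\text{if }|\gamma_k|=|\gamma_{k+1}|,\\
\partial\varphi_k/\partial x_2&=0&&\text{if }|\lambda_1|=|\lambda_2|,\\
\partial\varphi_{k-1}/\partial x_1&=0&&\text{if }|\gamma_{k-1}|=|\gamma_k|.
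\end{aligned}
\end{equation}
The shears add, respectively, a multiple of $y_{k+1}$ to $y_k$, of $x_2$ to $x_1$, and of $y_k$ to $y_{k-1}$. They do not interfere, because the third case excludes the other two.

A cycle with all the above properties is \emph{prepared}. It remains prepared under perturbations that keep $f$ near $P$ and $Q$ and keep its $1$-jet along the orbit of $w$.

We turn to the transitions from $Q$ to $P$. Put $\cH=W^u(Q)\cap W^s(P)$. The map $(y,x)$ identifies $\cH$ with a \emph{closed} subset of $\R^{k+u}\times\R^{k+s}$, namely the set where the parametrizations of the two manifolds agree. We give $\cH$ this topology.

A point $z\in\cH$ is isolated in the closure of its orbit. By composing $f$ with a diffeomorphism supported near $z$, we can therefore make any $C^\infty$-small change in the germ of the transition $(y,q)\mapsto(x,v)$ at $z$. We call this a \emph{local perturbation}. It keeps the cycle prepared, and it can be made independently at finitely many points on different orbits.

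We say that $z$ is \emph{regular} if the intersection is transverse at $z$ and $(y^-,y^c)$ are coordinates on $\cH$ near $z$. A local perturbation makes any $z$ regular without changing $x(z)$ or $y(z)$. Near a regular point, the set $\cH\cap\{y^-=y^-(z)\}$ carries a relation
\[
x^c=\Phi_z(y^c).
\]
Local perturbations realize any small change of the germ $\Phi_z$.

By the Kupka--Smale argument, carried out with local perturbations, we may suppose that $\cH$ has a regular point and that the intersection is transverse everywhere. Then $\cH$ is a $k$-dimensional submanifold, closed as a subset. A \emph{slice} is a connected component $\Sigma$ of $\cH\cap\{y^-=\alpha\}$, where $\alpha$ is a regular value of $y^-|_\cH$. If $a>0$, we require that $\alpha$ have a nonzero component in the eigenspace of modulus $|\gamma_1|$, which makes sense by \eqref{e.lead}.

Slices exist by Sard's theorem and have dimension $c$. If $a>0$, distinct points of a slice lie on different orbits, since $f$ multiplies the length of that component by $|\gamma_1|$.

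\section{Renormalizations}\label{s.renorm}

We call $f$ \emph{reducible} if it is a $C^\infty$-limit of diffeomorphisms with heterodimensional cycles of coindex one. Limits of reducible diffeomorphisms are reducible, so small local perturbations are allowed when we prove this property.

Let $f$ have a prepared cycle. Take finitely many regular points $z_j$ on different orbits, with a common value $y^-=\alpha$ and distinct values of $y^c$. Let $f_t$ be a smooth family of local perturbations at these points, with $f_0=f$, and let $\Phi_{j,t}$ be the corresponding germs. Given $A\in\K$ and $\beta\in\R^c$, consider the maps
\begin{equation}\label{e.branch}
\xi\longmapsto\gamma^{l}\bigl(\beta+t_0+A\lambda^{l'}\Phi_{j,t}(\xi)\bigr),\qquad l,l'\in\Z,
\end{equation}
with parameters $(t_0,t)$. We allow $l\ne0$ only if $\alpha=0$.

\begin{proposition}\label{p.renorm}
If finitely many of the maps \eqref{e.branch} form a center system with a regular cycle, then $f$ is reducible.
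\end{proposition}

\begin{proof}
\emph{The unfolding.} For small $\mu\in\R^a\times\R^c$, let $f_{\mu,t}$ be a perturbation of $f_t$ that replaces $\varphi$ by $\varphi+\mu$ near $w$. Its support is a fixed small ball around $w$, disjoint from the closures of the orbits of the $z_j$ and of the rest of the orbit of $w$. By \eqref{e.dense}, take $m,n\to\infty$ with $\gamma^m\lambda^n\to A$, and put
\[
\mu=\bigl(\Gamma_-^{-m}\alpha,\ \gamma^{-m}(\beta+t_0)\bigr)\longrightarrow0 .
\]

\emph{The return maps.} By regularity, $\xi=y^c$, $\eta=(y^--\alpha,q)$ and $v$ are coordinates of the ambient manifold near $z_j$. Let $Z$ and $\bar Z$ be points near $z_j$ and $z_{j'}$. Put
\[
m'=m+l,\qquad n'=n+l',\qquad W=(\Lambda^{n'}x,\ \Gamma_+^{-m'}\bar y^+).
\]
Let $V(x,Y^+)$ be the $v$-coordinate of a point near $w$, and let $V'(x,Y^+)$ be the $q$-coordinate of its image under $f^N$. Consider the equations
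\begin{equation}\label{e.cross}
\begin{gathered}
(\bar y^-,\bar y^c)=\mathrm{diag}(\Gamma_-,\gamma)^{m'}\bigl(\mu+\varphi(W)\bigr),\\
\bar q=\Gamma_s^{m'}V'(W),\qquad v=\Lambda_u^{-n'}V(W).
\end{gathered}
\end{equation}
They say that $Z$ passes near $P$ and reaches the point with coordinates $W$, makes the transition, and then passes near $Q$ and reaches $\bar Z$. So they imply $\bar Z=f_{\mu,t}^{\ell n'+N+\ell m'}(Z)$.

\emph{The limit.} The right-hand sides in the second line of \eqref{e.cross} tend to zero in $C^1$. In the first line, $W$ and its derivatives are $O(|\gamma|^{-m})$, while the matrix has norm $O(|\gamma|^m)$. So the nonlinear terms of $\varphi$ contribute $O(|\gamma|^{-m})$ in $C^1$.

The linear terms of $\varphi_i$, $i\le k$, acquire coefficients of size
\[
|\gamma_i|^{\ell m}|\lambda_p|^{\ell n}\ \text{ for }x_p,\qquad |\gamma_i/\gamma_p|^{\ell m}\ \text{ for }\bar y_p\quad(p>k).
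\]
The first tends to zero unless $|\gamma_i|=|\gamma_k|$ and $|\lambda_p|=|\lambda_1|$. The second tends to zero unless $|\gamma_i|=|\gamma_p|$. By \eqref{e.shear}, only the block $\partial\varphi^c/\partial x^c=I$ survives. Hence \eqref{e.cross} converges in $C^1$, parameters included, to
\[
\bar y^-=\Gamma_-^l\alpha=\alpha,\qquad\bar y^c=\gamma^l(\beta+t_0+A\lambda^{l'}x^c),\qquad\bar q=0,\qquad v=0 .
\]

This is \eqref{e.R} for the maps \eqref{e.branch}. Lemma~\ref{l.persist} gives parameters $(\mu,t)\to0$ for which $f_{\mu,t}$ has two hyperbolic periodic orbits with consecutive indices, connected in both directions.
\end{proof}

\section{Cycles of coindex one: Proof of Theorem~\ref{t.slice}}\label{s.coindex}

Throughout this section the cycle is prepared.

\subsection{Heteroclinic points on strong manifolds}

\begin{lemma}\label{l.strong}
If some $z\in\cH$ has $x^c(z)=0$ or $y^-(z)=0$, then $f$ is reducible.
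\end{lemma}

\begin{proof}
Make $z$ regular, and write $\xi_0=y^c(z)$, $X_0=x^c(z)$ and $L=D\Phi_z(\xi_0)$. We may assume that $L$ is invertible, with distinct singular values if $c=2$. In the latter case a suitable rotation composed with $L$ is symmetric, and so has eigenvalues of distinct moduli. Thus, for each $i\in\{0,\dots,c\}$, the matrix $AL$ is hyperbolic of index $i$ for a nonempty open set of $A\in\K$. We shall apply Lemma~\ref{l.common} and Proposition~\ref{p.renorm}, with parameter $t_0$.

\emph{Suppose $X_0=0$.} Take $\beta=\xi_0$ and $A$ such that $AL$ is hyperbolic of index one. The maps \eqref{e.branch} with exponents $(0,0)$ and $(0,l')$ both fix $\xi_0$, which is a sink for the second if $l'$ is large. The difference of the continuations has the invertible derivative
\[
(I-AL)^{-1}-(I-\lambda^{l'}AL)^{-1}=(1-\lambda^{l'})(I-AL)^{-1}AL\,(I-\lambda^{l'}AL)^{-1}.
\]

\emph{Suppose $y^-(z)=0$.} We may assume that $\xi_0$ and $X_0$ are nonzero and that $A_0L$ is hyperbolic, where $A_0=\xi_0/X_0$. For $l,l'\ne0$ put
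\[
A=A_0\frac{1-\gamma^{-l}}{1-\lambda^{l'}},\qquad A'=A\gamma^l\lambda^{l'},\qquad\beta=\xi_0-AX_0 .
\]
The maps with exponents $(0,0)$ and $(l,l')$ both fix $\xi_0$, with derivatives $AL$ and $A'L$. The difference of the continuations has derivative
\begin{equation}\label{e.diff}
(I-AL)^{-1}-(I-A'L)^{-1}\gamma^l .
\end{equation}

If $A_0\in\K$, let $l,l'\to+\infty$, so that $A\to A_0$. By \eqref{e.dense} we can make $A'L$ converge to a hyperbolic matrix whose index differs by one from that of $A_0L$. Then \eqref{e.diff} is invertible for large $l$.

Otherwise $c=1$ and $A_0<0$. Let $l\to+\infty$ and $l'\to-\infty$. Then $A$ is positive and tends to $0$, while $\gamma^{-l}A'\to-A_0$. So the indices are $0$ and $1$, and \eqref{e.diff} tends to $1-(A_0L)^{-1}\ne0$.
\end{proof}

\subsection{Folds of two-dimensional slices}

\begin{lemma}\label{l.fold}
If $c=2$ and the restriction of $x^c$ to a slice has a singular point $z$, then $f$ is reducible.
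\end{lemma}

\begin{proof}
After a local perturbation $z$ is regular and $\Phi_z$ has a fold there. This means that its derivative has rank one, and its second derivative along the kernel is not in the image.

Take orthonormal coordinates $(S,T)$ centered at $y^c(z)$, with the kernel as $S$-axis. Choose a rotation $A_0\in\K$ taking the image to the kernel. Then
\[
A_0\bigl(\Phi_z-x^c(z)\bigr)=\bigl(b_1T+O(S^2+T^2),\ -b_2S^2+O(|ST|+T^2+|S|^3)\bigr)
\]
with $b_1b_2\ne0$. Let $f_t$ be the local perturbation that adds $(0,tT)$ to this expression. For large $\rho$ put
\[
A=\rho A_0,\qquad t=\frac b\rho,\qquad\tilde S=b_1b_2\rho^2S,\qquad\tilde T=b_1^2b_2\rho^3T .
\]
Choose $\beta$ so that the map \eqref{e.branch} with $l=l'=0$ sends the origin to $(\tilde S,\tilde T)=(0,5)$. In the new coordinates this map is $G_b+O(\rho^{-1})$, in $C^1$ on compact sets.

By Proposition~\ref{p.henon} and Lemma~\ref{l.persist}(1), it has a regular cycle for some $b$ near $-2$. By Proposition~\ref{p.renorm}, $f_{b/\rho}$ is reducible. Now let $\rho\to\infty$.
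\end{proof}

\subsection{Pairs of points on one-dimensional slices}
Let $c=1$. At a regular point $z$ with $x^c(z)>0$, put $\kappa(z)=(\log\Phi_z)'(y^c(z))$. A \emph{pair} consists of two regular points $z_1,z_2$ on different orbits such that
\[
y^-(z_1)=y^-(z_2),\qquad 0<x^c(z_2)\in\lambda^\Z x^c(z_1),\qquad\Delta:=y^c(z_2)-y^c(z_1)>0 .
\]

\begin{lemma}\label{l.pair}
The diffeomorphism $f$ is reducible if it has a pair satisfying one of the following:
\begin{enumerate}[(i)]
\item $|\Delta\kappa(z_2)|>1$;
\item $|\Delta\kappa(z_2)|<1-\lambda^l$ and $|\Delta\kappa(z_1)|>\lambda^{-l}$ for some integer $l\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\xi_i=y^c(z_i)$. For an integer $l\ge1$, define $\beta$ by
\[
\xi_2-\beta=\frac{\Delta}{1-\lambda^l},\qquad\xi_1-\beta=\frac{\lambda^l\Delta}{1-\lambda^l},
\]
and put $A=(\xi_1-\beta)/x^c(z_1)>0$. For all $i,j\in\{1,2\}$ some map
\[
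F_{ij}=\beta+A\lambda^{l_{ij}}\Phi_{z_i},\qquad l_{ij}\in\Z,
\]
sends $\xi_i$ to $\xi_j$. The multiplier of $F_{ii}$ at $\xi_i$ is $(\xi_i-\beta)\kappa(z_i)$.

In case (i), for large $l$, the point $\xi_2$ is repelling and $\xi_1$ is attracting. In case (ii) the roles are reversed. The maps $F_{12}$ and $F_{21}$ give connections in both directions. The one ending at the attracting point is transverse.

Let $f_t$ multiply the germ $\Phi$ at the repelling point by $1+t$. This moves the repelling fixed point with nonzero speed, and changes neither the attracting point nor its image. So the other connection is unfolded, and Proposition~\ref{p.renorm} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{t.slice}}
Let $x^c$ be proper on the slice $\Sigma$. By Lemma~\ref{l.strong} we may assume that $a>0$ and that $x^c$ does not vanish on $\Sigma$.

Suppose $c=2$. A proper local diffeomorphism $\Sigma\to\R^2$ is onto. So $x^c|_\Sigma$ has a singular point, and Lemma~\ref{l.fold} applies.

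Suppose $c=1$. Changing the signs of both $x^c$ and $y^c$ if necessary, we have $x^c>0$ on $\Sigma$. Either $\Sigma$ is a circle, or it is a line and $x^c\to+\infty$ at both ends. In both cases, the value of $x^c$ at any non-critical point is also taken at another point of $\Sigma$.

\smallskip
\emph{Case 1: $y^c|_\Sigma$ has a critical point $z$.} We first arrange that $z$ is not critical for $x^c|_\Sigma$ and that $x^c(z')=x^c(z)$ for some other point $z'$ of the slice. If $z$ is not critical for $x^c$, this already holds. Otherwise, make both critical points nondegenerate by a local perturbation, and then move that of $y^c$ slightly. We find $z'$ on the other side of the critical point of $x^c$.

The points $z,z'$ are on different orbits. Perturb at $z'$, keeping $y^-(z')$ and $x^c(z')$, so that $z'$ is regular, $\Delta=|y^c(z)-y^c(z')|$ is nonzero, and $|\Delta\kappa(z')|\ne1$. An arbitrarily small perturbation at $z$, keeping its coordinates, now makes $z$ regular with $|\kappa(z)|$ as large as we wish. We obtain a pair. If $z=z_2$, then (i) of Lemma~\ref{l.pair} holds. If $z=z_1$, then (i) or (ii) holds, according as $|\Delta\kappa(z')|$ is greater or less than one.

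\smallskip
\emph{Case 2: $y^c|_\Sigma$ has no critical point.} Then all points of $\Sigma$ are regular. On $\Sigma$ we have $x^c=\Phi(y^c)$, where $\Phi$ is defined on an interval $(\xi_-,\xi_+)$ and tends to $+\infty$ at both ends.

If $\xi_-=-\infty$, fix $z_2$ with $\kappa(z_2)\ne0$. There are pairs $(z_1,z_2)$ with $y^c(z_1)\to-\infty$, and they eventually satisfy (i).

If $\xi_-$ is finite, take an extreme point of the set where $\Phi$ is minimal. Around it there is a compact interval $J$ on which $\Phi$ is not constant and $|(\xi-\xi_-)\Phi'/\Phi|<1/2$. For large $p$, choose an interval $J_p$ to the left of $J$ with $\Phi(J_p)=\lambda^{-p}\Phi(J)$. These intervals converge to $\xi_-$, so their lengths tend to zero, while the oscillation of $\log\Phi$ on them is constant. By the mean value theorem they contain points $z_1$ with $|\kappa(z_1)|\to\infty$. Each forms a pair with a point $z_2$ over $J$, and $\Delta$ is bounded away from zero. So (ii) eventually holds. \qed

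\section{Connections with strong invariant manifolds}\label{s.connect}

It remains to treat slices on which $x^c$ is not proper. We move a heteroclinic orbit onto a strong manifold without disturbing its earlier visits to the support of the perturbation. The idea of comparing the depths of these visits with the time spent near the saddle goes back to Ma\~n\'e \cite{M}. Perturbations by interpolation polynomials are used systematically in \cite{KH}.

\subsection{Further perturbation}
We first restate the separation condition. Let $D$ be the union of compact fundamental domains of $W^u(P)\setminus\{P\}$ and $W^s(Q)\setminus\{Q\}$. The components of $P$ and $Q$ in the compact set $\cC$ are invariant, and each is the intersection of the open and closed subsets containing it. So the cycle is separated if and only if there is an open set $U$ with
\begin{equation}\label{e.sep}
P,Q\in U,\qquad\partial U\cap\cC=\emptyset,\qquad\overline U\cap D=\emptyset .
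\end{equation}
Chain recurrence classes vary upper semicontinuously. Hence (a), like (b) and (c), is preserved by small perturbations that keep the cycle.

\begin{proposition}\label{p.push}
Let $r<\infty$. Let $f$ have a prepared cycle satisfying one of (a)--(c), and suppose that $x^c$ is not proper on a slice $\Sigma$. Then there are smooth diffeomorphisms, arbitrarily $C^r$-close to $f$, with a prepared cycle and a point of $\cH$ at which $x^c=0$ or $y^-=0$.
\end{proposition}

\begin{proof}
Choose Euclidean norms in the charts for which the linear maps are normal. Scale them so that the boxes
\[
U_P=\{|x|,|v|\le1\},\qquad U_Q=\{|y|,|q|\le1\}
\]
are small and disjoint.

\smallskip
\emph{Choice of the saddle.} Since $\Sigma$ is closed in $\R^{k+u}\times\R^{k+s}$, it contains a sequence of points $z$ with $x^c$ bounded and $|x|+|y|\to\infty$. All limits below refer to this sequence. Let $i,j\ge0$ be the least multiples of $\ell$ such that
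\[
|x(f^i(z))|\le1/2,\qquad|y(f^{-j}(z))|\le1/2 .
\]
Then $i+j\to\infty$, and
\begin{equation}\label{e.gain}
|x^c(f^i(z))|=O(|\lambda_1|^i),\qquad|y^-(f^{-j}(z))|=O(|\gamma_1|^{-j}).
\end{equation}
Let $T_P$ and $T_Q$ count the times in $[-j,i]$ at which the orbit is in $U_P$ and in $U_Q$. Then $T_P+T_Q\le i+j+1$.

Pass to a subsequence on which $i/(i+j)$ converges. If the limit is $1$, then
\begin{equation}\label{e.time}
i\to\infty,\qquad T_P\le(1+o(1))\,i .
\end{equation}
If the limit is $0$, the same holds for $j$ and $T_Q$. Otherwise both $i$ and $j$ tend to infinity, and $T_P\le i+1$ or $T_Q\le j$ along a subsequence. What follows is symmetric under the exchange of $(f,P,x^c)$ and $(f^{-1},Q,y^-)$, so we assume \eqref{e.time}.

\smallskip
\emph{The earlier visits.} The point $\hat x=f^i(z)$ lies in a fixed compact subset of $W^s_\loc(P)\setminus\{P\}$. Let $x^*$ be obtained from it by setting $x^c=0$, and put $e=|\hat x-x^*|$. By \eqref{e.gain}, $e=O(|\lambda_1|^i)$. We may assume $e>0$.

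Let $B$ be the open ball with center $x^*$ and a small fixed radius $\rho<1/4$. We choose $\rho$ so that $\overline B$ lies in $U_P$ and misses $P$ and the orbit of $w$, and so that no orbit visits $B$ twice without leaving $U_P$.

Let $p_1,\dots,p_K$ be the visits of the orbit of $z$ to $B$ before $\hat x$, in order of time. Let $v_l$ be the $v$-coordinate of $p_l$. It is nonzero, because the orbit returns to $B$. From $p_l$ on, at least $\log|v_l|^{-1}/\log\sigma$ consecutive points of the orbit lie in $U_P$. These stays are disjoint, so
\begin{equation}\label{e.budget}
K\le T_P,\qquad\sum_{l=1}^K\log|v_l|^{-1}\le T_P\log\sigma .
\end{equation}

It suffices to find a smooth diffeomorphism $h$, supported in $B$ and $C^r$-close to the identity, that sends one of the points $p_1,\dots,p_K,\hat x$ to $x^*$ and fixes the preceding ones. Indeed, for $h\circ f$ the cycle is still prepared, and $x^*$ is a heteroclinic point with $x^c=0$.

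\smallskip
\emph{Case (b).} We may take $r$ to be an integer. Let $\chi$ be a translate of a fixed bump function, supported in $B$ and equal to one on the ball of radius $\rho/2$. Put
\[
h=\mathrm{id}+(x^*-\hat x)\,\chi\prod_{l=1}^K\Bigl(1-\frac{\langle v,v_l\rangle}{|v_l|^2}\Bigr).
\]
This map fixes each $p_l$ and sends $\hat x$ to $x^*$. On $B$, the $l$-th factor is affine, and both it and its derivative are bounded by $|v_l|^{-1}$. By \eqref{e.budget},
\[
\|h-\mathrm{id}\|_{C^r}\le C(1+T_P)^r\,|\lambda_1|^i\sigma^{T_P}.
\]
This tends to zero by \eqref{e.time}, because $\theta_P>1$ means $|\lambda_1|\sigma<1$.

\smallskip
\emph{In case (a), $K$ is bounded.} Take $U$ as in \eqref{e.sep}, with $D$ containing $\{x=0,\ \sigma^{-1}\le|v|\le1\}$. Each iterate of $\Sigma$ is a connected subset of $\cC$, so it lies in $U$ or is disjoint from $U$. Therefore the set of times that the orbit of $z$ spends outside $U$ is the same for all $z\in\Sigma$. It is finite, since $P,Q\in U$. If $\rho$ is small, the last point of the stay that follows $p_l$ is close to $D$, and hence outside $U$. This bounds $K$.

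\smallskip
\emph{Cases (a) and (c).} Fix $r'>r$, with $r'<1+\theta$ in case (c), and fix a small $\varepsilon<\rho^{r'}$. Put $p_{K+1}=\hat x$ and
\[
d_l=|p_l-x^*|,\qquad \rho_l=\min(\rho,d_1,\dots,d_{l-1}).
\]
We claim that, far enough along the sequence, some $l$ satisfies
\begin{equation}\label{e.gap}
d_l<\varepsilon\quad\text{and}\quad d_l\le \rho_l^{\,r'} .
\end{equation}

Suppose not. Then every visit with $d_l<\varepsilon$ is preceded by a visit at distance less than $d_l^{1/r'}$ from $x^*$. Put $E=\log e^{-1}$, and let $n$ be the least integer with $E/(r')^n\le\log\varepsilon^{-1}$. Note that $n\to\infty$. Going back from $\hat x$, and using $|v_l|\le d_l$, we find $n$ distinct visits for which $\log|v_l|^{-1}$ is at least
\[
E/r',\quad E/(r')^2,\quad\dots,\quad E/(r')^n,
\]
respectively. In case (a) this contradicts the bound on $K$. In case (c), \eqref{e.time} and \eqref{e.budget} give
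\[
(1+o(1))\,i\log\sigma\ \ge\ \frac{(1-o(1))E}{r'-1}\ \ge\ \frac{(1-o(1))\,i\log|\lambda_1|^{-1}}{r'-1}.
\]
So $r'-1\ge\theta_P$, again a contradiction. This proves the claim.

Take $l$ as in \eqref{e.gap}. For small $\varepsilon$ we have $d_l<\rho_l/2$. The open ball of radius $\rho_l$ around $x^*$ contains no visit before $p_l$. A translation cut off in this ball sends $p_l$ to $x^*$, and its $C^r$-distance to the identity is at most
\[
Cd_l\rho_l^{-r}\le Cd_l^{\,1-r/r'}\le C\varepsilon^{1-r/r'}.
\]
Since $\varepsilon$ is arbitrary, the proof is complete.
\end{proof}

\subsection{Proof of Theorem~\ref{t.main}}
A $C^\infty$-neighborhood is defined by finitely many derivatives, so we may assume that $r$ is finite. After a first perturbation $f$ is $C^\infty$. By the theorem of Li and Turaev, it suffices to approximate $f$ by smooth diffeomorphisms with cycles of coindex one. So let $k\ge2$.

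Conditions (a)--(c) are symmetric under time reversal and survive the perturbations of Section~\ref{s.cycles}. We may therefore assume that the cycle is prepared and that $W^u(Q)$ is transverse to $W^s(P)$. Choose a slice. If $x^c$ is proper on it, Theorem~\ref{t.slice} applies. Otherwise, Proposition~\ref{p.push} gives arbitrarily $C^r$-close diffeomorphisms that are reducible by Lemma~\ref{l.strong}. \qed

\end{document}
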